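\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\mathcal G}
\newcommand{\mf}{\mathfrak}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{Cohomological representations are automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $G$ be a connected semisimple Lie group with finite centre and no compact factor, and let $K$ be a maximal compact subgroup. An irreducible unitary representation $\pi$ of $G$ is {\it cohomological} if $H^*(\mf g,K;\pi\otimes V)\neq0$ for some irreducible finite dimensional representation $V$. By Vogan and Zuckerman \cite{VZ}, these are the modules $A_{\mf q}(\lambda)$. If $\Gamma$ is a cocompact lattice and $m(\pi,\Gamma)$ is the multiplicity of $\pi$ in $L^2(\Gamma\backslash G)$, Matsushima's formula reads
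\begin{equation}\label{mat}
H^*(\Gamma,V)=\bigoplus_\pi m(\pi,\Gamma)\,H^*(\mf g,K;\pi\otimes V).
\end{equation}
The classification therefore gives vanishing theorems. To produce classes, one has to know that the multiplicities can be non-zero. Bergeron \cite[Questions 4.2 and 4.1]{B} states this classical question in two forms.

\begin{prob}\label{p1}
Does a given cohomological representation occur discretely in $L^2(\Gamma\backslash G)$ for some lattice $\Gamma$?
\end{prob}

\begin{prob}\label{p2}
Does it occur for some congruence subgroup of a given arithmetic form of $G$?
\end{prob}

The main existence theorem of \cite{B}, Th\'eor\`eme 0.5, answers Problem \ref{p2} for the representations $A_{\mf q}$ of $O(p,q)^0$ with Levi subgroup $U(1)^r\times O(p,q-2r)^0$, provided they are isolated in the automorphic dual. Conjecture 4.3 of \cite{B} predicts a positive answer to Problem \ref{p1} when $G$ has discrete series. We solve Problem \ref{p1} completely, with no hypothesis on isolation, on the rank or on the coefficients.

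\begin{thm}\label{T1}
The group $G$ has a cocompact arithmetic lattice $\Gamma_0$ with the following property: {\bf every} cohomological representation of $G$ occurs in $L^2(\Gamma\backslash G)$ for some congruence subgroup $\Gamma\subset\Gamma_0$.
\end{thm}

Problem \ref{p2} has a negative answer for certain forms of type $A_n$ (Clozel \cite{C2}) and $D_4$ (Bergeron and Clozel \cite{BC2}). We show that, for an absolutely simple real group, this can only happen when the Dynkin diagram has a symmetry.

\begin{thm}\label{T2}
Let $\mathbf G$ be a simply connected, absolutely almost simple group over a totally real field, of type $A_1$, $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$. Suppose that it is compact at all real places but one, where it gives the group $G$. Then every cohomological representation of $G$ occurs discretely in $L^2(\Gamma\backslash G)$ for some congruence subgroup $\Gamma$ of $\mathbf G$.
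\end{thm}

In particular, for $p+q$ odd, the conclusion of Bergeron's theorem holds for all $\mf q$, isolated or not. Both theorems come from a more general one, Theorem \ref{gen}. Theorem \ref{T1} also shows that the vanishing theorems deduced from \cite{VZ} are optimal.

\begin{cor}\label{C}
Suppose that $G$ is simple. The Betti number $b_i(\Gamma)$ is unbounded, as $\Gamma$ ranges over the cocompact lattices of $G$, if and only if $H^i(\mf g,K;\pi)\ne0$ for some non-trivial irreducible unitary $\pi$. This applies in particular to the least such degree $r_G$, tabulated in \cite[Table 8.2]{VZ}.
\end{cor}

Many cases were known. Discrete series occur by the limit multiplicity formulas \cite{C1}. Other families were obtained from theta series \cite{An,Li,Co}, from geodesic cycles \cite{MR,MS}, and from isolation properties \cite{BLS,B}. Using Arthur's classification \cite{A3}, Bergeron and Clozel \cite{BC1} proved the isolation properties needed for orthogonal groups. For the classical groups to which that classification applies, occurrence can be decided from the multiplicity formula; see \cite{AMR,Ta,DG}. For $G_2$ there are constructions by exceptional theta correspondences \cite{GG,BHLS}. To our knowledge only special representations had been treated for $F_4$, $E_6$, $E_7$ and $E_8$. Our proof is uniform in $G$. It uses the simple trace formula and the ordinary fundamental lemma, and no classification of automorphic representations. It does not prove the isolation conjecture \cite[Conjecture 3.1]{B}.

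\medskip

Arthur's conjectures suggest that $A_{\mf q}(\lambda)$ should come from an automorphic character of its Levi subgroup $L$; see \cite[\S3]{B}. In general $L$ is not an elliptic endoscopic group, but it can be reached through a chain of such groups. Chains of this kind appear in Ferrari's hyperendoscopy \cite{Fe,Da}. To climb the chain, one must show at each stage that the lifted representation contributes to the {\bf stable} trace formula, although non-tempered representations contribute with signs. We do so by parity: a stable trace and an endoscopic trace are written as $\sum a_x$ and $\sum\pm a_x$, where the $a_x$ are algebraic integers. The model is Hecke's calculation for $SL_2(\mathbb F_p)$, in which a difference of two multiplicities is an odd class number, so that their sum is odd too; compare \cite{LL}.

Sections 1 and 2 construct integral linear forms on real and $p$-adic characters. The chain is built in \S3, the trace formulas are compared in \S4, and the parity argument is in \S5. The statements above are deduced in \S6.

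\section{Characters of cohomological representations}

In this section $M$ is a connected reductive group over $\R$ with $M(\R)$ connected, $\vartheta$ is a Cartan involution, and $D_M$ is the Weyl discriminant. An infinitesimal character $\mu$ is {\it regular integral} if $\langle\mu,\alpha^\vee\rangle\in\Z\setminus\{0\}$ for all roots $\alpha$. We recall a theorem of Salamanca-Riba \cite{SR}, which extends \cite{VZ}.

\begin{thm}\label{SR}
An irreducible unitary representation with regular integral infinitesimal character is a module $A_{\mf q}(\lambda)$. Here $\mf q=\mf l+\mf u$ is a $\vartheta$-stable parabolic subalgebra, $\lambda$ is the differential of a unitary character of the Levi subgroup $L$, and the infinitesimal character $\lambda+\rho$ is dominant for a Borel subalgebra of $\mf q$. One can choose $\mf q$ so that $L$ has no compact simple factor.
\end{thm}

A {\it marking} is a triple $a=(\mf h,\mu,Y)$, where $\mf h$ is a real Cartan subalgebra, $\mu\in\mf h_\C^*$ is regular integral, and $Y\in\mf h$ is a small regular element with $\alpha(Y)>0$ for every real root $\alpha$ such that $\langle\mu,\alpha^\vee\rangle>0$. Let $\mf b_a\supset\mf h$ be the Borel subalgebra for which $\mu$ is dominant. If $\Theta$ is a virtual character with infinitesimal character $\mu$, then near $Y$ the function $(|D_M|^{1/2}\Theta)\circ\exp$ is a linear combination of the exponentials of the Weyl conjugates of $\mu$. Let $c_a(\Theta)$ be the coefficient of $e^\mu$. We put $c_a=0$ on the other infinitesimal characters.

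\begin{lem}\label{coef}
The values of $c_a$ on irreducible representations lie in $\Z[i]$. If $\pi=A_{\mf q}(\lambda)$ has infinitesimal character $\mu$, then $c_a(\pi)$ is a fourth root of unity when $\mf b_a$ is $M(\R)$-conjugate to a subalgebra of $\mf q$, and is zero otherwise.
\end{lem}
{\it Proof.} The virtual characters with infinitesimal character $\mu$ have a $\Z$-basis of standard modules $X=\mathrm{ind}_P^M\sigma$ \cite[\S6.6]{V}. Here $\sigma$ is a relative discrete series of the Levi factor $M_P$, with Harish-Chandra parameter $(\mf h',\mu')$. By the formula for induced characters, $c_a(X)=\sum c_{a'}(\sigma)$, the sum being over the $M_P(\R)$-classes of conjugates $a'$ of $a$ that lie in $\mf m_P$.

Suppose that $a$ itself lies in $\mf m_P$ and has real roots there. Let $Y_0$ be the sum of the corresponding positive coroots, so that $\mu(Y_0)>0$. Along the rays of direction $Y_0$ starting near $Y$, the numerator of $\Theta_\sigma$ is given by a single formula and is bounded. Hence $c_a(\sigma)=0$. The remaining terms lie on a fundamental Cartan subalgebra of $\mf m_P$, where Harish-Chandra's formula applies. As $\mu$ is regular, we find that $c_a(X)$ is a fourth root of unity if $(\mf h,\mu)$ is conjugate to $(\mf h',\mu')$, and is zero otherwise. This proves the first assertion.

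Zuckerman's character formula, transported by cohomological induction (\cite[\S9.4]{V}, \cite[\S8]{AJ}), writes $A_{\mf q}(\lambda)$ as a sum of standard modules with coefficients $\pm1$. There is one term for each $L$-class of pairs $(\mf h',\lambda+\rho')$, where $\mf h'\subset\mf l$ and $\rho'$ is the half sum of the roots of a Borel subalgebra of $\mf q$. Since $L$ is the normalizer of $\mf q$, distinct $L$-classes are not conjugate under $M(\R)$. The second assertion follows. \fin

Suppose that $\mu$ is imaginary on the centre. Then the real linear form $\mathrm{Re}\,\mu$ on $\mf h$ is a combination of the simple roots of $\mf b_a$. Let $d(a)$ be the number of simple roots which occur in it. If $A_{\mf q}(\lambda)$ has infinitesimal character $\mu$ and $\mf b_a\subset\mf q$, then $\mf h\subset\mf q\cap\bar{\mf q}=\mf l$ and $\lambda+\rho(\mf u)$ is imaginary, so that
\begin{equation}\label{re}
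\mathrm{Re}\,\mu=\mathrm{Re}\,\rho_L .
\end{equation}

\begin{lem}\label{mult}
Let $\pi=A_{\mf q}(\lambda)$, where $L$ has semisimple rank $d$ and no compact simple factor. There are markings $a_0,\dots,a_m$ and numbers $n_0,\dots,n_m\in\Z[i]$ such that
\begin{enumerate}
\item $\sum n_tc_{a_t}$ equals $1$ on $\pi$ and $0$ on every other irreducible unitary representation;
\item $n_0$ is a root of unity, $\mf b_{a_0}\subset\mf q$, $d(a_0)=d$, and $d(a_t)>d$ for $t\geq1$.
\end{enumerate}
\end{lem}
{\it Proof.} Take a maximally split Cartan subalgebra of $\mf l$, with a positive system compatible with a minimal parabolic subgroup of $L$. This gives a marking $a(\pi)$ with $\mf b_{a(\pi)}\subset\mf q$. The form $2\,\mathrm{Re}\,\rho_L$ is the sum of the positive non-imaginary roots of $\mf l$, and these include the highest root of each simple factor. So all the simple roots of $\mf l$ occur, and $d(a(\pi))=d$.

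Do the same for each of the finitely many irreducible unitary $\pi'=A_{\mf q'}(\lambda')$ with the infinitesimal character of $\pi$. If $c_{a(\pi')}(\pi'')\neq0$, Lemma \ref{coef} and (\ref{re}) show that a conjugate of $\mf q'$ is contained in $\mf q''$. Thus either $\pi''=\pi'$ or $d(a(\pi''))>d(a(\pi'))$. The matrix $(c_{a(\pi')}(\pi''))$ is therefore triangular over $\Z[i]$, with units on the diagonal, and we invert it. \fin

\section{An integrality lemma for $p$-adic characters}

Here $M$ is a connected reductive group over a finite extension $k$ of $\Q_p$, and $\psi$ is a non-trivial character of $k$. Let $T$ be a maximal torus, $\mf t_0\subset\mf t$ a lattice and $\nu\in\mf t^*$. Let $L\supset T$ be the twisted Levi subgroup whose roots are the $\alpha$ with $\nu(\alpha^\vee)=0$. Compact groups carry their probability measures, and $\overline\Z$ is the ring of algebraic integers. The next lemma is a stationary phase calculation of the kind made by Howe \cite{Ho} and by Adler and Spice \cite{AS}. The case $p=2$ is needed.

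\begin{lem}\label{padic}
Let $\gamma\in T(k)$ be regular and close enough to $1$. For $n$ large enough, every $r\geq n$ and every irreducible admissible representation $\Pi$ of $M(k)$,
$$\frac{|D_M(\gamma)|^{1/2}}{|D_L(\gamma)|^{1/2}}\int_{p^n\mf t_0}\Theta_\Pi(\gamma e^X)\,\psi(-p^{-2r}\nu(X))\,dX\in\overline\Z .$$
\end{lem}
{\it Proof.} Write $\mf m=\mf l\oplus V$ and $\mf l=\mf t\oplus\mf t'$, where $V$ and $\mf t'$ are sums of root spaces. Extend $\nu$ by zero on them; it is then $L$-invariant. Write $\psi\circ\nu=\psi_0\circ\nu_0$, where $\nu_0$ is a $\Q_p$-linear form and $\psi_0$ is a character of $\Q_p$ with kernel $\Z_p$. The form $\langle x,y\rangle=\nu_0([x,y])$ on $V$ is symplectic. Choose a self-dual lattice $V_0$, and a quadratic form $q:V_0\to\Z_p$ whose polar form is congruent to $\langle\,,\rangle$ modulo $2$. Choose a lattice $\mf l_0=\mf t_0\oplus\mf t_0'$. We require $\gamma$ to be compact and to act trivially modulo $p$ on $V_0$ and $\mf l_0$.

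The lattice $\mf j=p^n\mf l_0\oplus p^rV_0$ satisfies $[\mf j,\mf j]\subset p^{n-c}\mf j$, with $c$ a constant, and $p^{-2r}\nu_0([\mf j,\mf j])\subset\Z_p$. By the Campbell--Hausdorff formula, for large $n$ the set $J=\exp\mf j$ is a group and
$$\chi(\exp(A+p^rx))=\psi_0\big(p^{-2r}\nu_0(A)+\tfrac12q(x)\big)\qquad(A\in p^n\mf l_0,\ x\in V_0)$$
is a character of $J$ normalized by $\gamma$. Hence $\int_J\Theta_\Pi(\gamma g)\chi(g)^{-1}dg$ is the trace of $\gamma$ on the $(J,\chi)$-isotypic subspace of $\Pi$. This is a sum of roots of unity.

Put $V_1=(\gamma^{-1}-1)^{-1}V_0$ and substitute
$$\gamma g=e^{p^ry}\,\gamma l\,e^{-p^ry},\qquad l=e^A,\ A\in p^n\mf l_0,\ y\in V_1 .$$
For large $n$ this map is the linear isomorphism $(A,y)\mapsto(A,(\gamma^{-1}-1)y)$ plus a contraction, so it is a measure preserving bijection onto $J$. Campbell--Hausdorff gives $\chi(g)=\chi(l)\varphi(y)$, where
$$\varphi(y)=\psi_0\big(-\tfrac12\langle\gamma^{-1}y,y\rangle+\tfrac12q((\gamma^{-1}-1)y)\big).$$
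The function $\varphi$ is even. It is trivial on $V_0$ because $\gamma$ normalizes $\chi$, and
$$\varphi(y+y')\varphi(y)^{-1}\varphi(y')^{-1}=\psi_0(\langle(1-\gamma^{-1})y,y'\rangle).$$
So $\varphi$ is a non-degenerate quadratic character of $V_1/V_0$. Its mean is a Gauss sum, equal to a root of unity times $|V_1/V_0|^{-1/2}=|D_M(\gamma)/D_L(\gamma)|^{1/2}$.

Finally substitute $\gamma l=e^Y\gamma e^Xe^{-Y}$, with $X\in p^n\mf t_0$ and $Y\in p^n(\gamma^{-1}-1)^{-1}\mf t_0'$. This is again measure preserving. Since $\nu$ vanishes on $[\mf l,\mf l]\supset\mf t'$, we have $\chi(l)=\psi(p^{-2r}\nu(X))$. The trace is therefore a root of unity times the expression in the lemma. \fin

\section{A chain of endoscopic groups}

Let $F$ be a totally real field, $\Ga$ its absolute Galois group and $v_0$ a real place. We fix an embedding $\bar F\to\bar F_v$ for each place $v$. In \S\S3--5, $G$ is a simply connected semisimple $F$-group which is compact at the real places other than $v_0$. Let $R\supset\Delta$ be its roots and simple roots, $W$ its Weyl group, and $P\supset Q$ its weight and root lattices.

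Let $E/F$ be a totally imaginary quadratic extension, with character $\epsilon$. Let $\theta$ be an automorphism of $\Delta$ of order $1$ or $2$, and $F_1/F$ an extension whose degree is this order. For $\sigma\in\Ga$ put $\theta_\sigma=1$ if $\sigma$ fixes $F_1$, and $\theta_\sigma=\theta$ otherwise. The formula
$$\sigma^\circ=\epsilon(\sigma)\,\theta_\sigma$$
defines an action of $\Ga$ on $P$, hence an $F$-torus $T^\circ$. We call $(E,F_1,\theta)$ a {\it CM datum} for $G$ if
\begin{enumerate}
\item[(a)] modulo $W$, the action $\sigma^\circ$ is the $*$-action of $G$;
\item[(b)] some finite place $w$ is ramified in $E$ and inert in $F_1$;
\item[(c)] at each finite place, either $G$ is quasi-split or $T^\circ$ is anisotropic.
\end{enumerate}

Let $\pi=A_{\mf q}(\lambda)$ be a cohomological representation of $G(F_{v_0})$, with $\mf q$ chosen so that its Levi subgroup has no compact simple factor. A $\vartheta$-stable Borel subalgebra of $\mf q$ identifies the simple roots of $\mf l$ with a subset $I\subset\Delta$, and $\lambda$ with a dominant weight orthogonal to $I$. We call $(I,\lambda)$ the {\it type} of $\pi$. It is fixed by $\vartheta$. Complex conjugation $c$ acts on the weights of the fundamental Cartan subalgebra by $-\vartheta$, so (a) gives
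\begin{equation}\label{cart}
\vartheta=\theta_c,\qquad -\vartheta=c^\circ .
\end{equation}

\begin{thm}\label{gen}
Suppose that $G$ has a CM datum $(E,F_1,\theta)$. Every cohomological representation $\pi$ of $G(F_{v_0})$ whose type is fixed by $\theta$ occurs discretely in $L^2(\Gamma\backslash G(F_{v_0}))$ for some congruence subgroup $\Gamma\subset G(F)$.
\end{thm}

The proof ends in \S5. Put $E'=EF_1$. By (b), the decomposition group $\Ga_w$ maps onto $\mathrm{Gal}(E'/F)$ and contains an element with $\sigma^\circ=-1$.

We call a torus {\it special} if its character lattice has a basis permuted by an action of $\theta$, and $\sigma$ acts by $\epsilon(\sigma)\theta_\sigma$. A special torus is a product of copies of the norm one torus $U$ of $E/F$ and of $\mathrm{Res}_{F_1/F}U$. It is anisotropic at $w$, its real points are connected, and it becomes an induced torus over $E$. By Hilbert 90, its automorphic characters are determined by their base change to $E$.

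\paragraph{The first group.} The centre $Z(G)$ embeds in $T^\circ$. Put $M_0=(G\times T^\circ)/Z(G)$. Its centre is $T^\circ$, its roots are the $(\alpha,0)$, and its character lattice is
$$X=\{(x,y)\in P\times P:\ x-y\in Q\},$$
on which $\theta$ and $\sigma^\circ$ act diagonally. Let $T$ be the $F$-torus $(X,\sigma^\circ)$. Write $\tilde x=(x,x)$, and let $\omega_\alpha$ and $\omega_\alpha^\vee$ be the fundamental weights and coweights. The $\tilde\omega_\alpha$ and the $(0,\alpha)$ form a basis of $X$, so $T$ is special. The cocharacters $e_\alpha=(\omega_\alpha^\vee,-\omega_\alpha^\vee)$ are dual to the simple roots and are permuted by $\theta$.

By the {\it group of} a root datum with an action $\sigma^\circ$, we mean the quasi-split $F$-group whose $*$-action is $\sigma^\circ$ modulo the Weyl group. Let $R_I$ and $W_I$ be the root system and Weyl group generated by $I$. From now on $L$ denotes the group of $(X,R_I)$. Its derived group is simply connected and $D=L/L_{\rm der}$ is special. The character $\varpi=(2\rho(\mf u),0)$ is an $F$-homomorphism $L\to U$, and its stabilizer in $W$ is $W_I$.

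We extend $\pi$ to the representation $\tilde\pi=A_{\mf q}(\tilde\lambda)$ of the connected group $M_0(F_{v_0})$. By (\ref{cart}), its Levi subgroup is an inner form of $L_{v_0}$. Put $\mu_{v_0}=\tilde\lambda+\rho$, and $\mu_v=\rho$ at the other real places.

We use two standard facts about tori. Every Galois action lifting the $*$-action of a quasi-split group is that of a maximal torus \cite{Ra}. Over a $p$-adic field, an elliptic maximal torus transfers to every inner form, and its $H^1$ maps onto that of the group \cite[\S10]{K}.

\begin{lem}\label{tor}
The group $L$ has an anisotropic maximal torus $T_w$ over $F_w$ such that $H^1(F_w,T_w)\to H^1(F_w,L)$ is injective.
\end{lem}
{\it Proof.} Let $\alpha_1,\dots,\alpha_m$ represent the $\theta$-orbits in $I$, and let $y=s_{\alpha_1}\cdots s_{\alpha_m}\theta$ be the twisted Coxeter element. Let $\sigma\in\Ga_w$ act on $X$ by $\epsilon(\sigma)y^{\deg\sigma}$, where $\sigma$ induces the power $\deg\sigma$ of Frobenius. By (b), this is $\sigma^\circ$ modulo $W_I$, and its image contains $-1$ and $y$. It defines an anisotropic maximal torus $T_w$.

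By \cite[Theorem 1.2]{K}, it suffices to show that the coroots of $I$ vanish in the coinvariants of $X_*(T_w)$. Let $e_t$ be the sum of the $e_\alpha$ over the orbit of $\alpha_t$. Then $(1-y)e_t=s_{\alpha_1}\cdots s_{\alpha_{t-1}}\alpha_t^\vee$, so the $\alpha_t^\vee$ vanish in the coinvariants, by induction on $t$. Consequently $\theta x\equiv yx\equiv x$ for every cocharacter $x$, and the $\theta\alpha_t^\vee$ vanish too. \fin

\paragraph{The chain.} Put
$$R_i=\{\alpha\in R:\ \langle\varpi,\alpha^\vee\rangle\equiv0\bmod 2^i\}.$$
Then $R_0=R$, and $R_k=R_I$ for some $k\geq1$, which we fix. The basis $\Delta_i$ of $R_i$ made of positive roots is $\theta$-stable and contains $I$. Let $P_i$ be the weight lattice of $R_i$. Starting from $X_0=X$, define for $i\geq1$:
\begin{itemize}
\item $H_i$, the group of $(X_{i-1},R_i)$;
\item $M_i$, the group of $X_i=X_{i-1}\oplus P_i$, with roots $(\alpha,0)$ and coroots $(\alpha^\vee,\alpha^\vee)$ for $\alpha\in R_i$.
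\end{itemize}
The {\it chain} is the sequence $M_0,H_1,M_1,\dots,M_{k-1},H_k$. The derived group of $M_i$ is simply connected, and its quotient torus is special. There is a central extension $p_i:M_i\to H_i$ whose kernel $C_i$ is the special torus with character lattice $P_i$.

Let $\varpi_0=\varpi$. For $i\geq1$ let $\varpi_i\in P_i\subset X_i$ be given by $\langle\varpi_i,\alpha^\vee\rangle=2^{-i}\langle\varpi,\alpha^\vee\rangle$. Since $\sigma^\circ\varpi_i=\pm\varpi_i$, the element
$$s_i=\varpi_i(-1)\in X_i\otimes\C^*\subset\widehat M_i$$
is fixed by $\sigma^\circ$ and by $W_I$, and $s_i^2=1$. Its connected centralizer is $\widehat H_{i+1}$. Thus $H_{i+1}$ is an elliptic endoscopic group of $M_i$. As the derived group of $M_i$ is simply connected, the endoscopic datum is given by an embedding ${}^LH_{i+1}\to{}^LM_i$ \cite[Proposition 1]{La}, which we fix.

Let $L_i$ be the group of $(X_i,R_I)$. It is an extension of $L_{i-1}$ by $C_i$, and this extension {\bf splits}. Indeed, the fundamental weight $\omega\in P_i$ attached to $\alpha\in\Delta_i$ lifts to the character $(0,\omega)$ of $L_i$ if $\alpha\notin I$, and to $(-\tilde\omega_\alpha,\omega)$ if $\alpha\in I$. These lifts are Galois equivariant. Hence
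$$L_i\cong L\times Z_i,\qquad H_k\cong L\times Z_{k-1},$$
where $Z_i\cong C_1\times\dots\times C_i$ is central in $M_i$ and in $H_{i+1}$. We write $Z_M=Z_i$ for either of these two groups $M$.

Define automorphic characters $\zeta_M$ of $Z_M$ as follows. We start with $Z_0=1$. Transfer from $M_i$ to $H_{i+1}$ changes central characters in a fixed way \cite[\S4.4]{LS}, and it carries $\zeta_{M_i}$ to $\zeta_{H_{i+1}}$. We let $\zeta_{M_i}$ be the pull-back of $\zeta_{H_i}$. All representations of $M$ will transform by $\zeta_M$.

Through the $L$-embeddings, an infinitesimal character of $M$ then determines one of $M_0$, and so does a Satake parameter at an unramified place split in $E$. We say that the former {\it lies above} the latter. The infinitesimal characters above $\mu_v$ are the $x\mu_v+\mu^*$ with $x\in W$, where the shift $\mu^*$ is central and depends only on $M$ and $v$. They are regular integral.

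\begin{lem}\label{chi}
There are a unitary automorphic character $\chi_0$ of $H_k$ extending $\zeta_{H_k}$, and an automorphic quasi-character $\phi_0$ of $T(\A_E)$ with $|\phi_0|=|\rho_L|$, with the following properties.
\begin{enumerate}
\item At each real place, $\chi_0$ has infinitesimal character $\mu_v+\mu^*$.
\item Let $\beta$ be an automorphic character of $D$. At almost every place $u$ split in $E$, the Satake parameter of $\chi_0\beta$ lies above that of the principal series induced from $(\phi_0\beta_E)_u$.
\end{enumerate}
\end{lem}
{\it Proof.} We use a global version of the embedding $\xi_L$ recalled in \cite[\S3]{B}. Let $\eta$ be a unitary Hecke character of $E$ which extends $\epsilon$ and equals $z/|z|$ at infinity. Let $w_0\in W$ and $w_I\in W_I$ be the longest elements, $n$ the Tits lift of $w_Iw_0$, and $j\in W_F\setminus W_E$. Put
$$\xi_L(x)=\varpi(\eta(x))\rtimes x\quad(x\in W_E),\qquad \xi_L(j)=n\rtimes j .$$
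The element $n$ is fixed by $W_E$, and $j(n)$ is the Tits lift of $(w_Iw_0)^{-1}$. Hence $n\,j(n)=\varpi(-1)=\varpi(\eta(j^2))$. Also $\xi_L(j)$ inverts $\varpi$ and preserves the pinning of $\widehat L$. So $\xi_L$ extends $\widehat L\subset\widehat M_0$ to an embedding ${}^LL\to{}^LM_0$.

The elements $\xi_L(\sigma)$ act on the dual torus by $\sigma^\circ$ modulo $W_I$. Therefore $\xi_L$ factors through ${}^LH_1$, the resulting map to ${}^LM_1$ factors through ${}^LH_2$, and so on. The last map ${}^LL\to{}^LH_k$ differs from the natural one by a cocycle in $Z(\widehat H_k)$. This cocycle defines an automorphic character of $H_k$, which is unitary since the centre is anisotropic. By construction it extends $\zeta_{H_k}$, and its parameter lies above the image under $\xi_L$ of the parameter of the trivial representation of $L$. This image has infinitesimal character $\rho(\mf u)+\rho_L=\rho$, and its restriction to $W_E$ is $(\eta\circ\varpi)\,|\rho_L|$.

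To obtain $\chi_0$, multiply by $b_0\circ\tilde\lambda$. Here $\tilde\lambda:L\to U$ is defined over $F$ because $\theta\lambda=\lambda$, and $b_0$ is an automorphic character of $U$ which is $z\mapsto z$ at $v_0$ and trivial at the other real places. \fin

Since $\chi_0$ is unitary, property 1 shows that the shift $\mu^*$ of $H_k$ is imaginary.

\section{Comparison of trace formulas}

Let $M$ be a group of the chain. Test functions are regarded as measures on $Z_M\backslash M$ transforming by $\zeta_M^{-1}$, and they are $K$-finite at infinity. Orbital integrals then depend only on measures on tori, and we use Tamagawa measures. We write $\tau$ for Tamagawa numbers. The following results are used.

\medskip\noindent
{\bf (E1) Transfer.} At a real place, every test function has an endoscopic transfer \cite{Sh,CD}. At almost all finite places, the homomorphism of spherical Hecke algebras given by the $L$-embedding is a transfer \cite{N,W,Ha}. If the group is unramified with simply connected derived group, and $\kappa$ defines a ramified endoscopic group, the $\kappa$-orbital integrals of spherical functions vanish \cite[Proposition 7.5]{K}. On stable virtual characters of an endoscopic group $H$, transfer is given by
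\begin{equation}\label{tran}
(|D_M|^{1/2}\,\mathrm{Tran}\,\Theta)(\gamma)=\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\,(|D_H|^{1/2}\Theta)(\gamma_H),
\end{equation}
where $\Delta$ is the transfer factor without $\Delta_{IV}$ and $\gamma_H$ runs over stable classes.

\medskip\noindent
{\bf (E2) Transfer factors.} For $i\geq1$ the group $M_i$ is quasi-split, and we use the factors $\Delta_0$ attached to an $F$-pinning. Their product is the canonical adelic factor \cite[\S6.4]{LS}. In the definition \cite[\S3]{LS}, $\Delta_I$ and $\Delta_{III_1}$ are roots of unity, $\Delta_{II}$ is a product of values of $\chi$-data, and $\Delta_{III_2}$ is a character of the torus. At a finite place we can take $\chi$-data of finite order, so $\Delta$ is a root of unity at compact elements. At a real place we can take $z/|z|$, and on a chamber near $0$ the function $\Delta\circ\exp$ is a root of unity times the exponential which produces the shift of infinitesimal characters. For $M_0$ we normalize the local factors to have the same two properties. Their product is then a non-zero multiple of the adelic factor.

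\medskip\noindent
{\bf (E3) Elliptic terms.} Suppose that $f$ is supported, at one place, on elliptic elements which are strongly regular modulo $Z_M$. Let $I^M(f)$ be the elliptic part of the trace formula. Then (\cite[\S9]{K}, \cite[\S\S6.4, 7.3]{KS})
\begin{equation}\label{pre}
I^M(f)=\frac{\tau(M)}{\tau(Z_M)}\sum_\delta\ \sum_{\kappa\in\mf K(T_\delta/F)}O^\kappa_\delta(f).
\end{equation}
Here $\delta$ runs over the elliptic stable classes of the quasi-split form, modulo $Z_M(F)$. If $(\delta,\kappa)$ comes from an element $\delta_H$ of an endoscopic group, then $O_\delta^\kappa(f)$ is the stable orbital integral at $\delta_H$ of the transfer of $f$ for the adelic factor.

\medskip\noindent
{\bf (E4) Simple trace formula.} If $f$ has such a support at two finite places, then $I^M(f)$ equals the discrete part of the spectral side \cite[\S7]{A1}. In that part, the terms with regular infinitesimal character come only from the discrete spectrum \cite[\S3]{A2}. Transfer commutes with Arthur's multipliers, so an identity between such expressions, valid for all $f_\infty$, holds separately above each infinitesimal character \cite[Ch.~2, \S15]{AC}. Since $Z_M$ is anisotropic, the versions with central character follow by integrating over a compact group.

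\paragraph{The places.} Let $S_0$ be a finite set of finite places which contains $w$ and a place $w'$ whose Frobenius has $\sigma^\circ=-1$. Take it so large that outside $S_0$ all our data are unramified, $\chi_0$ included, and the fundamental lemma holds. Only finitely many non-trivial Galois extensions of $E'$ of degree at most $|W|$ are unramified outside $S_0$. For each of them, add to $S_0$ a new place of $F$ which splits completely in $E'$ but not in that extension. Call the resulting set $S$.

For $v\in S\setminus\{w\}$ put $T_v=T$, and at $w$ use Lemma \ref{tor}. Each $T_v$ is a maximal torus of $L_v$. By (c) it transfers to $M_{0,v}$, and we fix such an embedding.

\paragraph{Local linear forms.} Let $\mf h$ be a Cartan subalgebra of $\mf m_0(F_v)$. An {\it image} of $\mf h$ in $M$ is an embedding $j:\mf h\to\mf m(F_v)$ obtained by going down the chain: from $M_i$ to $H_{i+1}$ we use an admissible isomorphism of maximal tori, and from $H_i$ to $M_i$ a splitting of the Lie algebra extension. Then $j\mf h+\mf z_M$ is a Cartan subalgebra. Up to stable conjugacy, the images are indexed by a subset of $W_M\backslash W$, and we fix representatives. An image in $M$ determines the images in the earlier groups. If $\mf h$ comes from $L$, the trivial coset occurs, and we call it the {\it principal} image.

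Let $v$ be real and let $a=(\mf h,\mu,Y)$ be a marking of $M_0(F_v)$. Each image gives a marking $ja=(j\mf h+\mf z_M,\mu+\mu^*,jY)$ of $M(F_v)$, because the real roots of $M$ are among those of $M_0$. By (\ref{tran}) and (E2), for a stable virtual character $\Theta$ of the next endoscopic group,
\begin{equation}\label{trreal}
c_{ja}(\mathrm{Tran}\,\Theta)=\sum_{j'}z_{j'}\,c_{j'a}(\Theta).
\end{equation}
The sum is over the images $j'$ which extend $j$, and the $z_{j'}$ are roots of unity.

Let $v\in S$, of residue characteristic $p$. Fix a non-trivial character $\psi_v$ of $F_v$, and identify $\mathrm{Lie}\,U$ with $F$. Choose in this order a small regular $Y_v\in\mf t_v$, a small lattice $\Lambda_v=p^n\mf t_{v,0}$, and a large integer $r$. For an image $j$ of $\mf t_v$ in $M$, put
$$\ell_j(\Theta)=\frac{|D_M(e^{jY_v})|^{1/2}}{|D_L(e^{Y_v})|^{1/2}}\int_{\Lambda_v}\Theta\big(e^{j(Y_v+X)}\big)\,\psi_v(-p^{-2r}d\varpi(X))\,dX .$$
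We take $\Lambda_v$ so small that the Weyl translates of $Y_v+\Lambda_v$ are disjoint, that discriminants and transfer factors are constant on it, and that $\chi_0$ is trivial on each $e^{j\Lambda_v}$. The roots of $M$ orthogonal to $d\varpi$ correspond under $j$ to a subset of $R_I$. So $\ell_j$ is the expression of Lemma \ref{padic} multiplied by a non-negative power of $\sqrt p$. Only finitely many $j$ will be used, so our choices can be made to give
\begin{equation}\label{int}
\ell_j(\Pi_v)\in\overline\Z\quad\text{for all irreducible }\Pi_v .
\end{equation}

By the Weyl integration formula, $\ell_j(\Pi_v)=\mathrm{tr}\,\Pi_v(f_j)$ for a test function $f_j$ supported on the conjugates of $Z_M(F_v)e^{j(Y_v+\Lambda_v)}$. Its orbital integrals are read off from the definition of $\ell_j$. Comparing them gives
\begin{equation}\label{trfin}
f_j\ \text{ transfers to }\ \sum_{j'}z_{j'}f_{j'},
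\end{equation}
again with roots of unity $z_{j'}$. Push-forward by $p_i$ takes $f_j$ to $f_{p_ij}$, and $c_{ja}(\Theta\circ p_i)=c_{p_ija}(\Theta)$.

At $w$ let $j$ be the principal image and put $f_w=f_j$. The conjugacy classes $xj$ in the stable class of $j$ are indexed by
$$x\in\mathcal C_M=\ker\big(H^1(F_w,T_w\times Z_M)\to H^1(F_w,M)\big).$$
We include these embeddings in (\ref{int}). For a character $\kappa$ of $\mathcal C_M$ put
$$f_w^\kappa=\sum_{x\in\mathcal C_M}\kappa(x)f_{xj}.$$
The element $s_i$ defines a character of $\mathcal C_{M_i}$ with values $\pm1$.

Call $f^w=\otimes_{v\neq w}f_v$ {\it admissible} if $f_v$ is spherical at the finite places outside $S$ and is a combination of the $f_j$ at those in $S$. What matters in the next statement is that no power of $2$ appears in the constants.

\begin{prop}\label{comp}
Let $f^w$ be admissible on $M_i$.
\begin{enumerate}
\item If $g^w$ is an admissible transfer of $f^w$ to $H_{i+1}$, then
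$$I^{M_i}(f_w^{s_i}f^w)=z_i\,I^{H_{i+1}}(f_w^1g^w).$$
The constant $z_i$ is non-zero and independent of $f^w$. It is a root of unity if $i\geq1$.
\item If $i\geq1$, then $I^{M_i}(f_w^1f^w)=I^{H_i}(f_w^1\,p_{i*}f^w)$.
\end{enumerate}
\end{prop}
{\it Proof.} Let $M$ be any group of the chain. The action of $\Ga$ on $Z(\widehat M)$ factors through $\mathrm{Gal}(E'/F)$, which is a decomposition group at $w$. So $\ker^1(F,Z(\widehat M))=1$, and $Z(\widehat M)^{\Ga}=Z(\widehat M)^{\Ga_w}$ is a finite group. Kottwitz's formulas \cite{K,K2} give $\tau(M)=|Z(\widehat M)^\Ga|=|H^1(F_w,M)|$, and likewise for $Z_M$. Since $T_w$ is anisotropic, the map defining $\mathcal C_M$ is onto. Therefore
$$\frac{\tau(M)}{\tau(Z_M)}\,|\mathcal C_M|=\frac{|H^1(F_w,T_w\times Z_M)|}{|H^1(F_w,Z_M)|}=|H^1(F_w,T_w)|=:m ,$$
which is independent of $M$.

Let $\delta$ be a stable class which meets the support of $f_w$. Since $\Lambda_w$ is small, this identifies $T_\delta$ with $T_w\times Z_M$ over $F_w$ in a unique way. So $T_\delta$ is given by an action $\rho_\delta$ of $\Ga$ on the character lattice of $M$. We have $\rho_\delta(\sigma)\in W_M\sigma^\circ$ for all $\sigma$, and $\rho_\delta(\sigma)\in W_I\sigma^\circ$ for $\sigma\in\Ga_w$. The group $\mf K(T_\delta/F)=\widehat T_\delta^{\Ga}/Z(\widehat M)^{\Ga}$ injects into $\widehat T_\delta^{\Ga_w}/Z(\widehat M)^{\Ga_w}$, which is the dual of $\mathcal C_M$. By orthogonality of characters, for $\kappa=1$ or $s_i$ formula (\ref{pre}) becomes
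\begin{equation}\label{one}
I^M(f_w^\kappa f^w)=m\sum_\delta O_\delta^\kappa(f_wf^w),
\end{equation}
the sum being over the $\delta$ such that $\rho_\delta$ fixes $\kappa$.

We prove 1. Put $M=M_i$, $H=H_{i+1}$ and $s=s_i$, and let $W_s$ be the stabilizer of $s$ in $W_M$. For a non-zero term of (\ref{one}), the map $\sigma\mapsto\rho_\delta(\sigma)(\sigma^\circ)^{-1}$ gives a cocycle in $W_s/W_H$. Its restriction to $\mathrm{Gal}(\bar F/E')$ is a homomorphism. It is unramified outside $S$ by (E1). It is trivial at the places above $S\setminus S_0$, where $T_\delta$ is split. By the choice of $S$, this homomorphism is trivial. The cocycle is also trivial on $\Ga_w$, hence on all of $\Ga$.

Thus $\rho_\delta(\sigma)\in W_H\sigma^\circ$ for all $\sigma$. So $\delta$ comes from a unique stable class $\delta_H$ of $H(F)$ which meets the support of the function $f_w$ of $H$. Conversely, each such $\delta_H$ gives a term of (\ref{one}). At $\delta_H$, the transfer of $f_w$ reduces to the principal term of (\ref{trfin}). Now (E2), (E3) and formula (\ref{one}) for $(H,1)$ give assertion 1.

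We prove 2, using (\ref{one}) with $\kappa=1$ on both sides. A class $\delta$ of $H_i(F)$ which contributes lifts to $M_i(F_v)$ for all $v$. The torus $C_i$ satisfies the Hasse principle, so $\delta$ lifts to $M_i(F)$, uniquely modulo $C_i(F)$. The stable orbital integrals of $\delta$ and of its lift are integrals of the same function over the adelic points of the same homogeneous space. Their measures agree, because Tamagawa measures are compatible with exact sequences of tori. \fin

\section{The parity argument}

\paragraph{Choice of the data.} The group $U(F_\infty)$ is compact. So $U(F)$ meets
$$U(F_\infty)\prod_{v\in S}\varpi(e^{\Lambda_v})\prod_{v\notin S}U(\mathcal O_v)$$
in a finite group, and this group is trivial since $\Lambda_w$ is small. Hence there is an automorphic character $b$ of $U$, trivial at infinity and unramified outside $S$, such that
$$b(\varpi(e^X))=\psi_v(p^{-2r}d\varpi(X))\qquad(v\in S,\ X\in\Lambda_v).$$
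Put $\chi=\chi_0\cdot(b\circ\varpi)$ and $\phi=\phi_0\cdot(b\circ\varpi)_E$.

For $M$ in the chain, let $\mathcal A_M$ be the set of discrete automorphic representations which lie above $(\mu_v)$, are unramified outside $S$, and at each $v\in S$ are not killed by all the $f_j$. This set is finite. Each element gives a family of Satake parameters of $M_0$ at the places outside $S$ split in $E$. Choose an element $h$ of the spherical Hecke algebra of $M_0$ at finitely many of these places, equal to $1$ on the family of $\chi$ and to $0$ on all the other families which occur.

On $M_0$ let $f_{M_0}$ be the product of $h$, of the principal $f_j$ at the places of $S\setminus\{w\}$, and of the units at the other finite places different from $w$. Let $c_{M_0}$ be a product over the real places. Its factor at $v_0$ is the linear form $\sum n_tc_{a_t}$ which Lemma \ref{mult} attaches to $\tilde\pi$. Its factor at a compact place is $c_a$, for a marking with parameter $\mu_v$. Define $f_M$ and $c_M$ along the chain by (\ref{trreal}), (\ref{trfin}), the fundamental lemma and push-forward. Finally put
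$$\Sigma(M,\kappa)=\sum_{\Pi\in\mathcal A_M}m(\Pi)\,c_M(\Pi_\infty)\ \mathrm{tr}\,\Pi^\infty(f_w^\kappa f_M),$$
where $m(\Pi)$ is the multiplicity in the discrete spectrum.

\begin{lem}\label{par}
We have $\Sigma(M_i,s_i)=z_i\Sigma(H_{i+1},1)$ for $0\le i<k$. For $1\le i<k$ we have
$$\Sigma(H_i,1)=\Sigma(M_i,1)\equiv\Sigma(M_i,s_i)\pmod{2\overline\Z}.$$
\end{lem}
{\it Proof.} Our functions have elliptic regular support at $w$ and $w'$, so (E4) applies. The part of $f_\infty\mapsto I^M(f_\infty f_w^\kappa f_M)$ above $(\mu_v)$ is thus the virtual character
$$\Theta_{M,\kappa}=\sum_{\Pi\in\mathcal A_M}m(\Pi)\,\mathrm{tr}\,\Pi^\infty(f_w^\kappa f_M)\,\Theta_{\Pi_\infty}.$$
For $\kappa=1$ it is stable, by (\ref{one}). Proposition \ref{comp} gives
$$\Theta_{M_i,s_i}=z_i\,\mathrm{Tran}\,\Theta_{H_{i+1},1},\qquad\Theta_{M_i,1}=\Theta_{H_i,1}\circ p_i .$$
Applying $c_{M_i}$ yields the two equalities.

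By definition $\Sigma(M_i,\kappa)=\sum_x\kappa(x)a_x$, where $a_x$ is the same sum with $f_{xj}$ in place of $f_w^\kappa$. The operator $h$ acts by $0$ or $1$, so Lemma \ref{coef} and (\ref{int}) show that $a_x\in\overline\Z$. As $s_i(x)=\pm1$, the congruence follows. \fin

\begin{lem}\label{leaf}
If $r$ is large enough, $\Sigma(H_k,1)$ is a root of unity.
\end{lem}
{\it Proof.} By Lemma \ref{tor} the group $\mathcal C_{H_k}$ is trivial, so $f_w^1=f_w$. Let $\Pi$ give a non-zero term.

We first show that $\Pi$ is a character. We have $c_{ja_t}(\Pi_{v_0})\neq0$ for some $t$ and $j$. Let $\mu$ be the parameter of $a_t$. Write $\Pi_{v_0}=A_{\mf q'}(\lambda')$, using Theorem \ref{SR}. By Lemma \ref{coef} and (\ref{re}), the form $\mathrm{Re}\,\mu=\mathrm{Re}(\mu+\mu^*)$ is a combination of the simple roots $\alpha$ of $\mf l'$. These satisfy $\langle\mu,\alpha^\vee\rangle=1$. Since $\mu$ is regular integral for $R$, they are simple in $R$ for the chamber of $\mu$. Hence
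$$|I|\leq d(a_t)\leq\mathrm{rk}\,[\mf l',\mf l']\leq|I| .$$
It follows that $t=0$ and that $\mf l'$ is the whole Lie algebra, so $\Pi_{v_0}$ is a character. The derived group of $H_k$ is simply connected and quasi-split. By strong approximation, $\Pi$ is a character. Thus $m(\Pi)=1$ and $\Pi=\chi\beta$, for an automorphic character $\beta$ of $D$.

Next we show that $\beta=1$. Since $\mathrm{tr}\,\Pi_w(f_w)\ne0$, the character $\beta_w$ is trivial on the image of $e^{\Lambda_w}$. This is an open subgroup of $D(F_w)$ which does not depend on $r$. Since $h$ does not kill $\Pi$, Lemma \ref{chi} gives, for almost every place $u$ of $E$ split over $F$, an element $x\in W$ fixed by the Frobenius of $u$ such that
\begin{equation}\label{sat}
x\phi_u=\phi_u\,\beta_{E,u}.
\end{equation}
If $x\in W_I$, absolute values give $x\rho_L=\rho_L$, and so $x=1$.

Fix $x\notin W_I$, and let $E_x\in\{E,E'\}$ be its field of definition over $E$. Choose a cocharacter $y$ of $T$ over $E_x$ with $\langle x\varpi-\varpi,y\rangle\neq0$. Base change to $E_x$ and composition with $y$ turn $x\phi/(\phi\beta_E)$ into a Hecke character of $E_x$. On an open subgroup of the units at $w$, independent of $r$, the factors coming from $\phi_0$ and $\beta$ are trivial. What remains there is a fixed non-zero power of the base change of $b$, whose order tends to infinity with $r$. For large $r$, this Hecke character therefore has order greater than $4|W|$. So the places $u$ at which (\ref{sat}) holds for this $x$ have upper Dirichlet density less than $1/(4|W|)$.

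Summing over $x$, we get $\beta_{E,u}=1$ outside a set of upper density less than $1/4$. Now $D_E$ is a product of copies of $\mathbb G_m$ and $\mathrm{Res}_{E'/E}\mathbb G_m$. A non-trivial automorphic character of such a torus is non-trivial at a set of places of density at least $1/4$. Hence $\beta_E=1$, and so $\beta=1$.

It remains to compute the term $\Pi=\chi$, on which $h$ acts by $1$. At each place, every image occurs once in $f_{H_k}$ or in the transfer of a given marking, and its coefficient is a root of unity. Let $v\in S$. If $j$ is not principal, then $\chi(e^{jX})\psi_v(-p^{-2r}d\varpi(X))$ is given by a non-zero linear form $p^{-2r}d(x\varpi-\varpi)$. For large $r$ it is non-trivial on $\Lambda_v$, and $\ell_j(\chi)=0$. If $j$ is principal, then $\ell_j(\chi)=\chi(e^{jY_v})$ is a root of unity.

At $v_0$ only the marking $a_0$ contributes, and $n_0$ is a root of unity. The Cartan subalgebra of $a_0$ comes from $L$, and so do those at the compact places. Since $\mu_v$ is regular, only the principal image has the infinitesimal character $\mu_v+\mu^*$ of $\chi_v$. Its value on $\chi_v$ is a root of unity by Lemma \ref{coef}. \fin

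\noindent
{\it Proof of Theorem \ref{gen}.} By Lemmas \ref{par} and \ref{leaf} and descending induction, $\Sigma(H_1,1)$ is congruent to a root of unity modulo $2\overline\Z$. In particular it is non-zero, and so is $\Sigma(M_0,s_0)=z_0\Sigma(H_1,1)$.

Some discrete automorphic representation $\Pi$ of $M_0$ therefore gives a non-zero term. By the definition of $c_{M_0}$, we have $\Pi_{v_0}=\tilde\pi$, and $\Pi$ is trivial at the other real places. Now $M_0(F_\infty)=G(F_\infty)T^\circ(F_\infty)$. Restricting the forms of $\Pi$ to $G(F_\infty)$, we obtain a copy of $\pi$ in $L^2(\Gamma\backslash G(F_{v_0}))$ for a congruence subgroup $\Gamma$. \fin

\noindent
{\bf Remarks.} {\bf 1.} Because of the operator $h$, the representation $\Pi$ has the Satake parameters of $\phi$ at almost all places split in $E$. At these places it is the lift through $\xi_L$ of a character of $L$, as predicted in \cite[\S3]{B}.

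{\bf 2.} If $\lambda=0$, then $\phi$ is trivial on the centre $T^\circ$, so $\Pi$ has trivial central character. The map $M_0(\A)\to G_{\rm ad}(\A)$ is open and $T^\circ$ satisfies the Hasse principle. The forms of $\Pi$ are thus invariant under congruence subgroups of $G_{\rm ad}$. For trivial coefficients, Theorem \ref{gen} therefore holds for every group isogenous to $G$.

\section{Cohomological applications}

{\it Proof of Theorem \ref{T1}.} By taking products of lattices we may assume that $G$ is simple. A cohomological representation has the central character of a finite dimensional one. So we may replace $G$ by the real points of a simply connected algebraic group. Let $\theta$ be the automorphism of $\Delta$ induced by the Cartan involution.

Let $F$ be a real quadratic field, with real places $v_0$ and $v_1$. If $\theta=1$ put $F_1=F$. Otherwise let $F_1/F$ be quadratic, complex at $v_0$ and real at $v_1$. Choose a place $w$ inert in $F_1$, and then a totally imaginary $E/F$ ramified at $w$. Let $\mathbf G^*$ be the simply connected quasi-split group whose $*$-action is $\sigma^\circ$ modulo $W$. It is an inner form of $G$ at $v_0$, and of the compact form at $v_1$.

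By \cite[Theorem 1.2, Proposition 2.6]{K}, a family of classes in $\bigoplus_vH^1(F_v,\mathbf G^*_{\rm ad})$ is global if and only if its image in the dual of $Z(\widehat{\mathbf G^*_{\rm ad}})^{\Ga}$ is trivial. The group $H^1(F_w,\mathbf G^*_{\rm ad})$ maps onto that dual. So $\mathbf G^*$ has an inner form $\mathbf G$ which is $G$ at $v_0$, compact at $v_1$, and quasi-split at the finite places other than $w$. It is anisotropic, so its arithmetic subgroups are cocompact in $G$. Since $T^\circ$ is anisotropic at $w$, the triple $(E,F_1,\theta)$ is a CM datum for $\mathbf G$. Every type is fixed by $\vartheta=\theta$, and Theorem \ref{gen} applies. \fin

Theorem \ref{T2} is the case of a trivial $*$-action in the next statement.

\begin{thm}\label{T3}
Let $\mathbf G$ be a simply connected, absolutely almost simple group over a totally real field $F$, compact at the real places other than $v_0$. Suppose that $-1\in W$ and that $\mathbf G$ is not of type ${}^{3,6}D_4$. Then every cohomological representation of $\mathbf G(F_{v_0})$ whose type is fixed by the $*$-action occurs discretely for some congruence subgroup.
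\end{thm}
{\it Proof.} The $*$-action has an image of order at most $2$. Let $\theta$ generate it, and let $F_1$ be the field it cuts out. Since $-1\in W$, condition (a) holds for every $E$. Choose $w$ inert in $F_1$. By weak approximation there is a totally imaginary $E$, ramified at $w$, such that $E_v$ is a field different from $F_{1,v}$ at each of the finitely many finite places where $\mathbf G$ is not quasi-split. At these places the decomposition group contains an element acting by $-1$, so (c) holds. \fin

\noindent
{\it Proof of Corollary \ref{C}.} If no non-trivial $\pi$ has cohomology in degree $i$, then $b_i(\Gamma)$ is constant by (\ref{mat}). Otherwise, by the proof of Theorem \ref{T1}, such a $\pi$ is the component at $v_0$ of an automorphic representation $\Pi$ of $\mathbf G$ which is trivial at $v_1$. By strong approximation the finite part of $\Pi$ is infinite dimensional. So $m(\pi,\Gamma)$ is unbounded on congruence subgroups, and so is $b_i(\Gamma)$. \fin

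\paragraph{Orthogonal groups.} Let $\mathbf G$ come from a quadratic or quaternionic skew-hermitian form and give $SO(p,q)$ at $v_0$, with $p+q\geq5$. Consider $A_{\mf q}$ with Levi subgroup $\prod U(p_i,q_i)\times SO(p_0,q_0)^0$. By Theorem \ref{T3} and Remark 2 of \S5, it always occurs for a congruence subgroup if $p+q$ is odd. If $4$ divides $p+q$, it occurs as soon as $p_0+q_0>0$. This includes the representations of \cite[Th\'eor\`eme 0.5]{B}. When $p+q\equiv2\bmod4$, and in types $A_n$ ($n\geq2$) and $E_6$, we obtain an answer to Problem \ref{p2} only for the forms which have a CM datum. Theorem \ref{T1} has no such restriction.

\end{document}
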